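\documentclass{siamltex}
\usepackage{amsfonts,amsmath,amssymb,stmaryrd}

\def\T{\mathcal{T}}
\def\M{\mathcal{M}}
\def\R{\mathcal{R}}
\def\U{\mathcal{U}}
\def\S{\mathcal{S}}
\def\N{\mathcal{N}}
\def\K{\mathcal{K}}
\def\V{\mathbb{V}}
\def\W{\mathbb{W}}
\def\D{\mathbb{D}}
\def\TT{\mathbb{T}}
\def\Bis{\mathfrak{B}}
\def\bF{\mathbf{F}}
\def\bz{\mathbf{z}}
\def\bv{\mathbf{v}}
\def\bw{\mathbf{w}}
\def\eps{\epsilon}
\def\gen{{\rm gen}}
\def\dist{{\rm dist}}
\def\tr{{\rm tr}\,}
\def\refine{\textsf{refine}}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Instance optimality of standard adaptive finite element methods for eigenvalue clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Optimal convergence rates of adaptive finite element methods (AFEM) for eigenvalue clusters of the Laplacian were established by Gallistl and, for higher-order elements, by Bonito and Demlow. These results require a small bulk parameter, a fine initial mesh, and a gap between the cluster and the rest of the spectrum. We remove all three hypotheses and strengthen the conclusion from rate optimality to instance optimality. The algorithm is the usual one, with Lagrange elements of any degree and D\"orfler marking with any parameter $\theta<1$. After finitely many steps, its error is smaller than the best approximation error of the relevant eigenspaces on every bisection mesh with at most a fixed fraction of the elements. The fraction is independent of the cluster, except that it depends on the multiplicity of any eigenvalue that the cluster splits. The argument also shows that the standard AFEM for Poisson's problem is instance optimal in every space dimension and for every $\theta<1$.
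\end{abstract}

\begin{keywords}
eigenvalue clusters, adaptivity, D\"orfler marking, instance optimality, a posteriori error estimates
\end{keywords}

\begin{AM} 65N12, 65N15, 65N25, 65N30, 65N50 \end{AM}

\pagestyle{myheadings}
\thispagestyle{plain}

\section{Introduction}\label{sec:intro}

Adaptive finite element methods (AFEM) for elliptic eigenvalue problems have a well-developed optimality theory, but it rests on hypotheses that a user cannot check. We study these hypotheses for the Dirichlet Laplacian on a bounded, connected, polyhedral Lipschitz domain $\Omega\subset\mathbb R^d$, $d\ge2$. Let $(\cdot,\cdot)$ be the $L_2(\Omega)$ inner product and $a(u,v):=(\nabla u,\nabla v)$. The eigenvalues $0<\lambda_1<\lambda_2\le\dots$ and $L_2$-orthonormal eigenfunctions $u_j\in H_0^1(\Omega)$ satisfy
\begin{equation}\label{eq:evp}
a(u_j,v)=\lambda_j(u_j,v),\qquad v\in H_0^1(\Omega).
\end{equation}
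On a mesh $\T_\ell$ with finite element space $\V_\ell$, the discrete eigenvalues $\lambda_{\ell,1}\le\lambda_{\ell,2}\le\dots$ and $L_2$-orthonormal eigenfunctions $u_{\ell,j}\in\V_\ell$ satisfy
\begin{equation}\label{eq:devp}
a(u_{\ell,j},v)=\lambda_{\ell,j}(u_{\ell,j},v),\qquad v\in\V_\ell.
\end{equation}
The target is the cluster $\{\lambda_j\}_{j\in J}$, where $J$ is an arbitrary finite nonempty set of indices. We put
\[
\bar J:=\{i:\lambda_i=\lambda_j\text{ for some }j\in J\},\qquad
m:=\#\{j\in\bar J:\lambda_j=\lambda_i\text{ for some }i\notin J\}.
\]
Thus $m$ is the total multiplicity of the eigenvalues that $J$ splits. The customary gap assumption says that $m=0$, or equivalently $J=\bar J$.

The meshes are produced by the loop
$$
\textsf{solve}\rightarrow\textsf{estimate}\rightarrow\textsf{mark}\rightarrow\textsf{refine}.
$$
The indicator $\eta_\ell(T)^2$ is the sum over $j\in J$ of the squared residual indicators of the computed eigenpairs. Given $\theta\in(0,1)$, the step \textsf{mark} returns a set $\M_\ell\subset\T_\ell$ with the D\"orfler property \cite{Dor96}
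\begin{equation}\label{eq:dorfler}
\sum_{T\in\M_\ell}\eta_\ell(T)^2\ge\theta\sum_{T\in\T_\ell}\eta_\ell(T)^2,
\end{equation}
whose cardinality is at most $C_{\rm mark}$ times the smallest possible one.

Optimal rates for this algorithm were proved for simple eigenvalues in \cite{DXZ08}, for multiple eigenvalues in \cite{DHZ15}, and for clusters and linear elements in \cite{Gal15}. Bonito and Demlow \cite{BD16} extended the last result to all polynomial degrees, with a threshold for $\theta$ that does not depend on the cluster. Mixed and non-self-adjoint problems are treated in \cite{BGGG17,WBY26}. The theorem of \cite{BD16} assumes that $\theta$ is small, that $\T_0$ is fine, and that $m=0$. Convergence without a rate is known from any initial mesh \cite{GMZ09}, and optimal rates from coarse meshes are known for compactly perturbed source problems \cite{BHP17}.

Besides \cite{BD16}, two works on Poisson's problem are closest to ours. Diening and Storn \cite{DS26} recently proved rate optimality of D\"orfler marking for every $\theta<1$. Diening, Kreuzer and Stevenson \cite{DKS16} proved {\it instance optimality} of a modified maximum marking strategy in two dimensions; see \cite{IP21} for higher degrees. Instance optimality means that each adaptive mesh competes with every mesh having a fixed fraction of its elements. It implies all optimal rates but is not implied by them. It is also available for an algorithm with coarsening \cite{BDD04}, while for unmodified maximum marking optimal rates were obtained in \cite{Li26}. We know of no instance optimality result for D\"orfler marking without coarsening, even for Poisson's problem and small $\theta$.

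We prove such a result for every $J$, every $\theta<1$ and every initial mesh (Theorem~\ref{t:main}). When $m=0$ it implies that for all sufficiently large $\ell$ and all bisection meshes $\T$,
\begin{equation}\label{eq:intro}
\#\T\le\#\T_\ell/C\qquad\Longrightarrow\qquad\sum_{j\in J}\lambda_{\ell,j}<\sum_{j\in J}\lambda_{\T,j}.
\end{equation}
Here $\lambda_{\T,j}$ are the discrete eigenvalues on $\T$, and $C$ is independent of the cluster and of $\T_0$. Eigenfunction errors obey a corresponding bound. When $m>0$, the errors on $\T$ are summed over $\bar J$ and $C$ is multiplied by $(1+m)^2$. The rates of \cite{BD16} follow without any of the three hypotheses (Corollary~\ref{c:rates}). Theorem~\ref{t:source} is the counterpart for Poisson's problem.

The main point is a new way of counting marked elements. The classical argument \cite{Ste07,CKNS08} bounds each $\#\M_\ell$ by the size of an entire comparison mesh, and it needs an algebraic rate in order to sum these bounds. We instead fix one competitor $\T^*$ and charge $\#\M_\ell$ only to those bisections of $\T^*$ that the algorithm itself performs during the next few steps. This is possible because the finest common coarsening of two accurate meshes is accurate, a fact related to the lower diamond estimate of \cite{DKS16}. Every bisection of $\T^*$ is then charged a bounded number of times.

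Two further ingredients are needed. To allow all $\theta<1$ we use the estimator concentration property of \cite{DS26}. We prove it in a form in which the concentration set does not depend on the solution, so that the constants do not depend on $\#J$. To handle split eigenvalues, we must allow the computed eigenfunctions to move within an eigenspace from step to step. Like \cite{DHZ15,Gal15,BD16} we pass to a theoretical estimator, but ours is attached to exact eigenfunctions that vary with $\ell$. A telescoping sum of resolvents controls their motion.

Notation and preliminary results are collected in \S\ref{sec:prelims}. In \S\ref{sec:main} we establish the two ingredients and then prove the optimality theorems.

\section{Preliminaries}\label{sec:prelims}

\subsection{Finite element meshes and spaces}\label{subsec:meshes}

Fix a conforming simplicial macro-triangulation $\T_\circ$ of $\Omega$, labeled so as to satisfy the matching condition of \cite{Ste08}. Let $\TT$ be the set of its conforming refinements by newest-vertex bisection. For $\T\in\TT$, the space $\V(\T)\subset H_0^1(\Omega)$ consists of the continuous piecewise polynomials of degree at most $r$, and $G_\T$ is the Ritz projection onto it. The algorithm starts from any $\T_0\in\TT$ with $\dim\V(\T_0)\ge\max J$. We replace the subscript $\T_\ell$ by $\ell$.

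We write $\|\cdot\|_D$ for the $L_2(D)$ norm, $\|\cdot\|:=\|\cdot\|_\Omega$, and $|||\cdot|||:=a(\cdot,\cdot)^{1/2}$. Constants hidden in $\lesssim$ and $\simeq$ depend only on $\T_\circ$ and $r$. Those in $\lesssim_\theta$ may also depend on $\theta$ and $C_{\rm mark}$.

Simplices are closed, $h_T:={\rm diam}(T)$, and $\gen(T)$ is the number of bisections leading to $T$. We recall some facts from \cite{BDD04,Ste08}. The meshes in $\TT$ are uniformly shape regular and $h_T\simeq2^{-\gen(T)/d}$. Intersecting elements of a mesh differ in generation by a bounded amount. The simplices of generation $i$ form a mesh $\U_i\in\TT$. For $\M\subset\T$ there is a coarsest conforming refinement $\refine(\T,\M)$ in which all elements of $\M$ are bisected, and the algorithm sets $\T_{\ell+1}:=\refine(\T_\ell,\M_\ell)$.

Let $\Bis(\T)$ be the set of simplices bisected in passing from $\T_\circ$ to $\T$, so that $\#\Bis(\T)=\#\T-\#\T_\circ$. We write $\T\le\T'$ if $\Bis(\T)\subset\Bis(\T')$. Any $\T,\T'\in\TT$ determine meshes $\T\vee\T'$ and $\T\wedge\T'$ in $\TT$ by
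\[
\Bis(\T\vee\T')=\Bis(\T)\cup\Bis(\T'),\qquad\Bis(\T\wedge\T')=\Bis(\T)\cap\Bis(\T').
\]
The first is the overlay \cite{CKNS08}. To obtain the second, start from $\T_\circ$ and repeatedly mark the current elements lying in $\Bis(\T)\cap\Bis(\T')$. By minimality of \refine, all resulting meshes are coarser than both $\T$ and $\T'$. Taking $\T'=\T$ shows that $\T$ is reached with at most $\#\T$ marks. The closure estimate of \cite{BDD04,Ste08} therefore gives, for any sequence of meshes generated by \refine,
\begin{equation}\label{eq:closure}
\#\T_L\lesssim\#\T_k+\sum_{\ell=k}^{L-1}\#\M_\ell,\qquad 0\le k\le L.
\end{equation}

\subsection{Error estimators and AFEM}\label{subsec:est}

Let $\K:=(-\Delta)^{-1}:L_2(\Omega)\to H_0^1(\Omega)$ and $\D:=\K L_2(\Omega)$. For $v\in\D$, $\phi\in\V(\T)$ and $\S\subset\T$, define
\[
\eta(v,\phi;\S)^2:=\sum_{T\in\S}\Big(h_T^2\|\Delta(v-\phi)\|_T^2+h_T\|\llbracket\nabla\phi\rrbracket\|_{\partial T\cap\Omega}^2\Big),
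\]
where $\llbracket\cdot\rrbracket$ is the jump across a face. This is a seminorm in $(v,\phi)$, and inverse estimates give
\begin{equation}\label{eq:inverse}
\eta(0,\phi;\T)\lesssim|||\phi|||.
\end{equation}
We put $\eta_\T(v;\S):=\eta(v,G_\T v;\S)$ and $\eta_\T(v):=\eta_\T(v;\T)$. The energy error and the total error are given by
\begin{gather*}
Q_\T(v,y):=a(v-G_\T v,y-G_\T y),\qquad Q_\T(v):=Q_\T(v,v),\\
E_\T(v)^2:=Q_\T(v)+\sum_{T\in\T}|T|^{2/d}\min_{p\in\mathbb P_r}\|\Delta v-p\|_T^2 .
\end{gather*}
Both decrease under refinement. The standard reliability and efficiency bounds \cite{Ver13} read
\begin{equation}\label{eq:releff}
\eta_\T(v)\simeq E_\T(v)\lesssim\|\Delta v\|.
\end{equation}
For a tuple $\bv$ of functions, quadratic quantities such as $Q_\T$, $E_\T^2$ and $\eta_\T^2$ are summed over the components.

Veeser \cite{Vee16} proved that $Q_\T(v)\simeq\sum_{T\in\T}\min_{p\in\mathbb P_r}\|\nabla(v-p)\|_T^2$ for $v\in H_0^1(\Omega)$. Each element of $\T\wedge\T'$ is an element of $\T$ or of $\T'$. Hence
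\begin{equation}\label{eq:meet}
E_{\T\wedge\T'}(v)^2\lesssim E_\T(v)^2+E_{\T'}(v)^2.
\end{equation}

Given a discrete eigenpair on $\T$, let $w_{\T,j}:=\lambda_{\T,j}\K u_{\T,j}$, so that $G_\T w_{\T,j}=u_{\T,j}$. With $\bw_\ell:=(w_{\ell,j})_{j\in J}$, the computable indicators in \eqref{eq:dorfler} are
\[
\eta_\ell(T)^2:=\eta_\ell(\bw_\ell;\{T\})^2=\sum_{j\in J}\Big(h_T^2\|\lambda_{\ell,j}u_{\ell,j}+\Delta u_{\ell,j}\|_T^2+h_T\|\llbracket\nabla u_{\ell,j}\rrbracket\|^2_{\partial T\cap\Omega}\Big).
\]
We abbreviate $\eta_\ell(\S):=\eta_\ell(\bw_\ell;\S)$ and $\eta_\ell:=\eta_\ell(\T_\ell)$. If a discrete eigenvalue is multiple, the solver may return any orthonormal eigenfunctions.

We need a variant of the quasi-error of \cite{CKNS08} that is exactly monotone. Let $\bar\eta\simeq\eta$ be defined like $\eta$, with $|T|^{1/d}$ in place of $h_T$. For $0<\gamma\le1$ set
\[
F_\T(v):=\min_{\phi\in\V(\T)}\big\{|||v-\phi|||^2+\gamma\,\bar\eta(v,\phi;\T)^2\big\}.
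\]
The minimizer depends linearly on $v$, so $F_\T$ is a quadratic form on $\D$.

\begin{lemma}[Monotone quasi-error]\label{l:F}
There are $c_1,C_1>0$, depending only on $\T_\circ$ and $r$, such that for $v\in\D$, $\T\le\T'$ and $\M\subset\T\setminus\T'$,
\begin{gather}
0\le F_\T(v)-Q_\T(v)\le C_1\gamma\,\eta_\T(v)^2,\qquad\gamma E_\T(v)^2\lesssim F_\T(v)\lesssim E_\T(v)^2,\label{eq:Fequiv}\\
F_\T(v)-F_{\T'}(v)\ge\max\big\{0,\ c_1\gamma\big(\eta_\T(v;\M)^2-C_1\gamma\,\eta_\T(v)^2\big)\big\}.\label{eq:Fred}
\end{gather}
\end{lemma}

\begin{proof}
The upper bounds in \eqref{eq:Fequiv} follow by taking $\phi=G_\T v$. The lower bounds hold because $F_\T(v)$ dominates both $Q_\T(v)$ and $\gamma$ times the second term of $E_\T(v)^2$.

Let $\phi$ be the minimizer for $\T$. Then
$|||\phi-G_\T v|||^2=|||v-\phi|||^2-Q_\T(v)\lesssim\gamma\eta_\T(v)^2$.
By \eqref{eq:inverse},
\[
\eta_\T(v;\M)^2\lesssim\bar\eta(v,\phi;\M)^2+\gamma\eta_\T(v)^2 .
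\]
Bisection halves volumes, and $\nabla\phi$ does not jump inside the elements of $\T$. Therefore
$\bar\eta(v,\phi;\T')^2\le\bar\eta(v,\phi;\T)^2-(1-2^{-1/d})\bar\eta(v,\phi;\M)^2$.
Inserting $\phi$ in the definition of $F_{\T'}(v)$ gives \eqref{eq:Fred}.
\end{proof}

\subsection{Coarse initial meshes}\label{subsec:coarse}

We first show that the algorithm resolves the cluster by itself. The argument adapts that of Garau, Morin and Zuppa \cite{GMZ09}. It uses the fact that an eigenfunction cannot be a polynomial on an open set. Indeed, $-\Delta p=\lambda p$ with $\lambda>0$ forces the polynomial $p$ to vanish, while eigenfunctions are analytic and $\Omega$ is connected.

\begin{lemma}[Vanishing mesh size]\label{l:h}
For any $\T_0$, $\max_{T\in\T_\ell}h_T\to0$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
Fix $f\in L_2(\Omega)$. The sequence $F_\ell(\K f)$ decreases and so converges. Thus \eqref{eq:Fred} and \eqref{eq:releff} give $\limsup_\ell\eta_\ell(\K f;\M_\ell)^2\lesssim\gamma\|f\|^2$. Since $\gamma$ is arbitrary, $\eta_\ell(\K f;\M_\ell)\to0$.

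We have $|||u_{\ell,j}|||^2=\lambda_{\ell,j}\le\lambda_{0,j}$. Hence along a subsequence $\lambda_{\ell,j}\to\mu_j>0$ and $u_{\ell,j}\to v_j$ in $L_2(\Omega)$ for all $j\in J$, with $\|v_j\|=1$. By \eqref{eq:releff}, $\eta_\ell(w_{\ell,j}-\mu_j\K v_j)\to0$ along this subsequence. Consequently $\eta_\ell(\M_\ell)\to0$, and then $\eta_\ell\to0$ by \eqref{eq:dorfler}. Using \eqref{eq:releff} again, $|||w_{\ell,j}-u_{\ell,j}|||\to0$. So $v_j=\mu_j\K v_j$ is an eigenfunction.

If some $T$ belonged to all but finitely many $\T_\ell$, then $v_j|_T$ would be a polynomial, which is impossible. So every element is eventually bisected. Each generation is finite, and the claim follows.
\end{proof}

Let $\W_j$ be the full eigenspace of $\lambda_j$. Let $x_{\T,j}$ be the $L_2$ projection of $u_{\T,j}$ onto $\W_j$, which is also its energy projection. Put $\delta_{\T,j}:=\lambda_{\T,j}-\lambda_j\ge0$, with $\delta_{\T,j}:=\infty$ if $j>\dim\V(\T)$. The next lemma collects perturbation estimates of classical type. In it we omit the subscript $\T$ except on discrete eigenpairs.

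\begin{lemma}[Fine meshes]\label{l:fine}
For $0<\eps\le\frac12$ there is $H>0$, depending on $\eps$, $J$, $\T_\circ$ and $r$, with the following property. If $\T\in\TT$ and $\max_{T\in\T}h_T\le H$, then for $j\in\bar J$ and $y\in\W_j$:
\begin{enumerate}
\item[(i)] $\delta_j>0$ and $E(w_j-x_j)\le\eps\delta_j^{1/2}$. The numbers $Q(w_j)$, $Q(x_j)$ and $|||u_{\T,j}-x_j|||^2$ differ from $\delta_j$ by at most $\eps\delta_j$.
\item[(ii)] $|Q(x_j,y)-\delta_j(x_j,y)|\le\eps\delta_j^{1/2}Q(y)^{1/2}$ and $E(y)^2\le2Q(y)$.
\item[(iii)] Let $I:=\{i:\lambda_i=\lambda_j\}$ and $\W_{\T,I}:={\rm span}\{u_{\T,i}\}_{i\in I}$. Then
\[
(1-\eps)\sum_{i\in I}\delta_i\le\sum_{i\in I}Q(u_i)\le\sum_{i\in I}\min_{\phi\in\W_{\T,I}}|||u_i-\phi|||^2\le(1+\eps)\sum_{i\in I}\delta_i .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $O(\cdot)$ and $o(1)$ refer to $H\to0$. They are uniform in $\T$ and may depend on $J$. Write $u:=u_{\T,j}$, $\mu:=\lambda_{\T,j}$, $\lambda:=\lambda_j$, and drop the index $j$ elsewhere. We have $\mu\to\lambda$. Since $\K$ is compact, $\rho:=\sup_{\|f\|=1}Q(\K f)^{1/2}\to0$. Moreover
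\begin{equation}\label{eq:rho}
E(\K f)\le(\rho+H)\|f\|,\qquad\|v-Gv\|\le\rho\,Q(v)^{1/2},
\end{equation}
the second bound by duality.

Let $g:=w-u=w-Gw$. Then $(g,u_i)=(\mu/\lambda_i-1)(u,u_i)$ for all $i$. The indices with $\lambda_i\ne\lambda$ give $\|u-x\|=O(\|g\|)$. The others give $\delta\|x\|\le\lambda\|g\|$ and
\begin{equation}\label{eq:ident}
\delta\,(x,y)=\lambda(g,y)=a(g,y)=Q(w,y),\qquad y\in\W_j.
\end{equation}
Since $\|g\|\le\rho Q(w)^{1/2}$ and $Q(w)$ is bounded, $\|u-x\|\to0$. Next, $w-x=\K(\delta x+\mu(u-x))$, so \eqref{eq:rho} yields $E(w-x)=o(1)Q(w)^{1/2}$. Taking $y=x$ in \eqref{eq:ident} now shows that $\delta=(1+o(1))Q(w)$. Here $Q(w)>0$, since otherwise $u=w$ would be a piecewise polynomial eigenfunction. Together with the identity $|||u-x|||^2=\delta+\lambda\|u-x\|^2$, this proves (i).

The first part of (ii) follows from \eqref{eq:ident} and (i). For the second, Poincar\'e's inequality gives $\min_{p\in\mathbb P_r}\|\Delta y-p\|_T\lesssim\lambda h_T\|\nabla(y-Gy)\|_T$.

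For (iii), write $x_i=\sum_{k\in I}X_{ik}u_k$ for $i\in I$. Then $XX^t$ is the Gram matrix of the $x_i$, so all singular values of the square matrix $X$ tend to one. Thus $\sum_{i\in I}Q(u_i)=(1+o(1))\sum_{i\in I}Q(x_i)$, which gives the first inequality. The second is trivial. For the third, approximate $u_k$ by $\sum_i(X^{-1})_{ki}u_{\T,i}$. The squared errors sum to at most $\|X^{-1}\|_2^2\sum_i|||x_i-u_{\T,i}|||^2$, and (i) applies.
\end{proof}

\section{Main result}\label{sec:main}

\subsection{Comparison with two meshes}\label{subsec:comparison}

For a single function $v$, and with $\R$ depending on $v$, an estimate of the following type is the estimator concentration property of Diening and Storn \cite{DS26}. They derive it from fractional Sobolev stability of the Ritz projection. We use instead a multilevel splitting on bisection meshes, as in \cite{CNX12}, together with a discrete form of the IMS localization formula \cite{CFKS87}. This produces one set $\R$ for all $v$.

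\begin{lemma}[Uniform estimator concentration]\label{l:conc}
For every $\eps>0$ there is $C_\eps$, depending only on $\eps$, $\T_\circ$ and $r$, with the following property. For all $\T\le\T'$ in $\TT$ there is $\R\subset\T$ such that $\#\R\le C_\eps(\#\T'-\#\T)$ and
\[
\eta_\T(v;\T\setminus\R)\le\eta_{\T'}(v)+\eps\,|||G_{\T'}v-G_\T v|||\qquad\text{for all }v\in\D.
\]
\end{lemma}

\begin{proof}
{\it Step 1: the set $\R$.} Consider the graph with vertex set $\bigcup_i\U_i$ in which two simplices are adjacent if they intersect and their generations differ by at most one. It has bounded degree. Passing through ancestors, we see that the graph distance satisfies
\begin{equation}\label{eq:graph}
\dist(S,S')\le1+|\gen(S)-\gen(S')|\qquad\text{if }S\cap S'\ne\emptyset.
\end{equation}
Let $\N:=\Bis(\T')\setminus\Bis(\T)$, which we may assume nonempty. For an integer $k$ put
\[
\R:=\{T\in\T:\dist(T,\N)\le3k\}.
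\]
Then $\#\R\le C(k)\#\N=C(k)(\#\T'-\#\T)$ and $\T\setminus\R\subset\T'$. The function $\psi:=G_{\T'}v-G_\T v$ lies in $\V(\T')$ and is $a$-orthogonal to $\V(\T)$. By the triangle inequality it suffices to prove, for all $k$ above a threshold depending only on $\T_\circ$, that
\begin{equation}\label{eq:goal}
\eta(0,\psi;\T\setminus\R)\lesssim k^{-1}|||\psi|||.
\end{equation}

{\it Step 2: multilevel splitting.} In this step $c$ is an integer depending only on $\T_\circ$. It is enlarged finitely many times and is fixed afterwards. Let $h_i:=2^{-i/d}$ and $\S_i:=\T'\wedge\U_i$. For each interior Lagrange node of $\S_i$ choose an element of $\S_i$ containing it. Define $I_i\psi\in\V(\S_i)$ at this node as the value of the $L_2$ projection of $\psi$ onto $\mathbb P_r$ on the chosen element. Put $I_{-1}:=0$.

Elements of $\S_i\setminus\T'$ have generation $i$. So $\psi-I_i\psi$ vanishes on $S\in\S_i$ unless $S$ intersects an element of $\S_i$ of generation $i$. In that case all elements of $\S_i$ meeting $S$ have generation at least $i-c$, and $I_i$ reproduces $\V(\U_{i-c})$ on $S$. (We read $\V(\U_i)=\{0\}$ for $i<0$.) Local $L_2$ stability of $I_i$ gives $\|\psi-I_i\psi\|\lesssim\min_{\phi\in\V(\U_{i-c})}\|\psi-\phi\|$. We now use the classical multilevel estimate \cite{BY93,Osw94}
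\[
\sum_{i\ge0}h_i^{-2}\min_{\phi\in\V(\U_i)}\|\psi-\phi\|^2\lesssim|||\psi|||^2,\qquad\psi\in H_0^1(\Omega).
\]
Together with Friedrichs' inequality, it shows that $\sum_ih_i^{-2}\|(I_i-I_{i-1})\psi\|^2\lesssim|||\psi|||^2$.

Expand $(I_i-I_{i-1})\psi=\sum_{\alpha\in A_i}\psi_\alpha$ in the nodal basis of $\V(\S_i)$, keeping only nonzero terms and taking the index sets $A_i$ disjoint. Then $\psi=\sum_\alpha\psi_\alpha$ is a finite sum. By $L_2$ stability of the nodal basis,
\begin{equation}\label{eq:stable}
\sum_ib_i^2\lesssim|||\psi|||^2,\qquad b_i^2:=h_i^{-2}\sum_{\alpha\in A_i}\|\psi_\alpha\|^2 .
\end{equation}
For $\alpha\in A_i$, let $\omega_\alpha$ be the union of the elements of $\S_i$ containing the corresponding node, and choose $S_\alpha\in\U_i$ containing that node. The node lies in the support of $\psi-I_i\psi$ or of $\psi-I_{i-1}\psi$. Hence the elements forming $\omega_\alpha$ have generations between $i-c$ and $i$. For $\alpha\in A_i$ and $\beta\in A_n$ we obtain the following.
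\begin{enumerate}
\item[(a)] If $\omega_\alpha$ meets $\omega_\beta$, then $\dist(S_\alpha,S_\beta)\le c+|i-n|$.
\item[(b)] If $\omega_\alpha$ meets $T\in\T'$, then $\dist(S_\alpha,T)\le c+|i-\gen(T)|$ and $i\le\gen(T)+c$.
\item[(c)] If $\dist(S_\alpha,\N)>c$, then $\psi_\alpha\in\V(\T)$.
\end{enumerate}
The distance bounds follow from \eqref{eq:graph}. The last bound in (b) holds because $\omega_\alpha$ is a union of elements of $\T'$ of generation at least $i-c$, one of which meets $T$. For (c), if $\psi_\alpha\notin\V(\T)$, then one of the elements of $\S_i$ forming $\omega_\alpha$ is a proper descendant of an element of $\T$. Its parent belongs to $\N$.

Finally, let $i\le n$. We integrate $a(\psi_\alpha,\psi_\beta)$ by parts on each element of $\U_i$, placing all derivatives on $\psi_\alpha\in\V(\U_i)$. The supports on each level have bounded overlap. Inverse and trace estimates on $\U_i$ and $\U_n$ therefore give
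\begin{equation}\label{eq:scs}
\begin{aligned}
\sum_{\alpha\in A_i}\sum_{\beta\in A_n}|a(\psi_\alpha,\psi_\beta)|
&\lesssim(h_i^{-1}b_i)(h_nb_n)+(h_i^{-1/2}b_i)(h_n^{1/2}b_n)\\
&\lesssim2^{-|n-i|/(2d)}\,b_ib_n .
\end{aligned}
\end{equation}
The two products come from the element and the face integrals, respectively.

{\it Step 3: the part far from $\N$.} Define
\[
\chi_\alpha:=\min\{1,k^{-1}(\dist(S_\alpha,\N)-c)_+\},\qquad\psi^{\rm far}:=\sum_\alpha\chi_\alpha\psi_\alpha .
\]
By (c), $\sum_\alpha\chi_\alpha^2\psi_\alpha$ belongs to $\V(\T)$, so it is $a$-orthogonal to $\psi$. Subtracting this relation and symmetrizing, we find
\[
|||\psi^{\rm far}|||^2=-\frac12\sum_{\alpha,\beta}(\chi_\alpha-\chi_\beta)^2a(\psi_\alpha,\psi_\beta).
\]
By (a), \eqref{eq:scs} and \eqref{eq:stable},
\[
|||\psi^{\rm far}|||^2\lesssim k^{-2}\sum_{i,n}(c+|i-n|)^2\,2^{-|i-n|/(2d)}b_ib_n\lesssim k^{-2}|||\psi|||^2 .
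\]
Thus $\eta(0,\psi^{\rm far};\T\setminus\R)\lesssim k^{-1}|||\psi|||$ by \eqref{eq:inverse}.

{\it Step 4: the remainder.} We have $\psi-\psi^{\rm far}=\sum_i\xi_i$, where $\xi_i:=\sum_{\alpha\in A_i}(1-\chi_\alpha)\psi_\alpha\in\V(\U_i)$ and $|||\xi_i|||\lesssim b_i$. Let $k\ge2c$, and let $T\in\T\setminus\R$ have generation $n$. Suppose that $\alpha\in A_i$, $\chi_\alpha<1$, and $\omega_\alpha$ meets $T$. Then (b) gives $3k<\dist(T,\N)\le2c+|i-n|+k$ and $i\le n+c$. Hence $i\le n-k$, and only these levels contribute to the indicator on $T$.

Since $\nabla\xi_i$ jumps only across faces of $\U_i$, we have $\eta(0,\xi_i;\U_n)\lesssim(h_n/h_i)^{1/2}b_i$ for $n\ge i$. Young's convolution inequality and \eqref{eq:stable} yield
\[
\eta(0,\psi-\psi^{\rm far};\T\setminus\R)^2\lesssim\sum_n\Big(\sum_{i\le n-k}2^{-(n-i)/(2d)}b_i\Big)^2\lesssim2^{-k/d}|||\psi|||^2 .
\]
This completes the proof of \eqref{eq:goal}.
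\end{proof}

The next statement replaces the usual comparison lemma. Its point is that only bisections common to two accurate meshes are counted.

\begin{proposition}[Two-mesh comparison]\label{p:two}
For $0<\vartheta<1$ there are $\kappa,C>0$, depending only on $\vartheta$, $\T_\circ$ and $r$, with the following property. Let $\T,\T^a,\T^b\in\TT$, and let $\bv$ be a finite tuple in $\D$ with
\[
E_{\T^a}(\bv)^2+E_{\T^b}(\bv)^2\le\kappa\,\eta_\T(\bv)^2 .
\]
Then there is $\R\subset\T$ such that
\[
\eta_\T(\bv;\R)^2\ge\vartheta\,\eta_\T(\bv)^2,\qquad\#\R\le C\,\#\big((\Bis(\T^a)\cap\Bis(\T^b))\setminus\Bis(\T)\big).
\]
\end{proposition}

\begin{proof}
Let $\T':=\T\vee(\T^a\wedge\T^b)$. Then $\#\T'-\#\T$ is the cardinality on the right. By \eqref{eq:releff}, monotonicity and \eqref{eq:meet},
\[
\eta_{\T'}(\bv)^2\lesssim E_{\T^a\wedge\T^b}(\bv)^2\lesssim\kappa\,\eta_\T(\bv)^2 .
\]
Also $|||G_{\T'}\bv-G_\T\bv|||^2\le Q_\T(\bv)\lesssim\eta_\T(\bv)^2$. We apply Lemma~\ref{l:conc} to each component, with the same $\R$, and obtain $\eta_\T(\bv;\T\setminus\R)^2\lesssim(\kappa+\eps^2)\eta_\T(\bv)^2$. Now choose $\kappa$ and $\eps$ small in terms of $1-\vartheta$.
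\end{proof}

\subsection{A theoretical estimator for arbitrary clusters}\label{subsec:theoretical}

We measure the error by
\[
e_\ell^2:=\sum_{j\in J}(\lambda_{\ell,j}-\lambda_j),
\]
which is nonincreasing by the min-max principle. Let $\gamma\in(0,\frac12]$; its value is fixed in Lemma~\ref{l:proxy}. Let $H$ be given by Lemma~\ref{l:fine} with $\eps=\gamma$. Let $\ell_0$ be the first level at which $\max_{T\in\T_\ell}h_T\le H$. It is finite by Lemma~\ref{l:h}. For $\ell\ge\ell_0$, let $s_\ell$ be the integer power of two with $s_\ell/2<e_\ell^2\le s_\ell$.

Equip $\overline\W:={\rm span}\{u_j\}_{j\in\bar J}$ with the $L_2$ inner product. Let $\bF_\T$ be the symmetric operator on $\overline\W$ that maps each eigenspace into itself and satisfies $(\bF_\T y,y)=F_\T(y)$ for $y\in\W_j$, $j\in\bar J$. It is positive semidefinite and decreases under refinement. Its trace is $\sum_{j\in\bar J}F_\T(u_j)$. For $\ell\ge\ell_0$ define
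\[
B_\ell:=(\bF_\ell+s_\ell)^{-1},\qquad z_{\ell,j}:=(\delta_{\ell,j}+s_\ell)B_\ell x_{\ell,j}\in\W_j,\qquad\bz_\ell:=(z_{\ell,j})_{j\in J}.
\]
Our theoretical estimator is $\eta_\ell(\bz_\ell;\cdot)$.

Let $y\in\overline\W$. Applying Bessel's inequality for the $u_{\ell,j}$ to each eigenspace component of $y$ gives $\sum_{j\in J}(x_{\ell,j},y)^2\le\|y\|^2$. Hence
\begin{equation}\label{eq:bessel}
\sum_{j\in J}(Mx_{\ell,j},x_{\ell,j})\le\tr M
\end{equation}
for every symmetric positive semidefinite $M$ on $\overline\W$. Since $\delta_{\ell,j}\le s_\ell$ and $s_\ell B_\ell\le{\rm Id}$, it follows that
\begin{equation}\label{eq:ztrace}
F_\T(\bz_\ell)\le4s_\ell^2\,\tr(\bF_\T B_\ell^2)\le4\,\tr\bF_\T,\qquad\T\in\TT.
\end{equation}

\begin{lemma}[Estimator equivalence]\label{l:proxy}
One can choose $\gamma\le\min\{\frac12,\theta/(4C_1)\}$, depending only on $\theta$, $\T_\circ$ and $r$, so that for all $\ell\ge\ell_0$:
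\begin{enumerate}
\item[(i)] $\eta_\ell(\bz_\ell)^2\simeq\eta_\ell^2\simeq s_\ell$;
\item[(ii)] $F_\ell(\bz_\ell)-F_{\ell+1}(\bz_\ell)\gtrsim_\theta s_\ell$;
\item[(iii)] every $\R\subset\T_\ell$ with $\eta_\ell(\bz_\ell;\R)^2\ge\frac{1+\theta}2\eta_\ell(\bz_\ell)^2$ satisfies $\eta_\ell(\R)^2\ge\theta\eta_\ell^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit $\ell$ from $F$, $Q$, $E$, $s$, $\delta_j$, $x_j$, $w_j$ and $z_j$. The function $\Delta w_j$ is a piecewise polynomial of degree $r$, so $E(w_j)^2=Q(w_j)$. Thus $\eta_\ell^2\simeq e_\ell^2\simeq s$ by \eqref{eq:releff} and Lemma~\ref{l:fine}(i).

Let $y:=z_j-x_j\in\W_j$. Then $(\bF+s)y=\delta_jx_j-\bF x_j$, and therefore
\[
Q(y)\le F(y)\le\big[\delta_j(x_j,y)-Q(x_j,y)\big]-(F-Q)(x_j,y).
\]
By \eqref{eq:Fequiv}, \eqref{eq:releff} and Lemma~\ref{l:fine}(ii), the forms satisfy $0\le F-Q\lesssim\gamma Q$ on $\W_j$. The Cauchy--Schwarz inequality for $F-Q$ and Lemma~\ref{l:fine} then give $Q(y)\lesssim\gamma\delta_j^{1/2}Q(y)^{1/2}$. Consequently
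\[
\eta_\ell(z_j-w_j)\lesssim E(y)+E(x_j-w_j)\lesssim\gamma\delta_j^{1/2}.
\]
Summing over $j$, we find $C_2$, depending only on $\T_\circ$ and $r$, such that
\[
|\eta_\ell(\bz_\ell;\S)-\eta_\ell(\S)|\le C_2\gamma\,\eta_\ell\qquad\text{for all }\S\subset\T_\ell .
\]
Choose $\gamma$ so small that $\beta:=C_2\gamma$ satisfies
\[
\beta\le\tfrac12,\qquad(1-\beta)\sqrt{(1+\theta)/2}-\beta\ge\sqrt\theta,\qquad\sqrt\theta-\beta\ge(1+\beta)\sqrt{\theta/2}.
\]
The first two conditions give (i) and (iii). The third and \eqref{eq:dorfler} give $\eta_\ell(\bz_\ell;\M_\ell)^2\ge\frac\theta2\eta_\ell(\bz_\ell)^2$. As $C_1\gamma\le\theta/4$, (ii) follows from \eqref{eq:Fred}.
\end{proof}

The functions $\bz_\ell$ change with $\ell$. We next show that on a given mesh $\T_t$, all but boundedly many of the earlier $\bz_\ell$ are well resolved relative to $s_\ell$. Traces of resolvents serve as potentials, somewhat as in \cite{BSS12}.

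\begin{lemma}[Summability]\label{l:sum}
The sequence $(s_\ell)_{\ell\ge\ell_0}$ takes each value at most $p$ times, where $p\lesssim_\theta1+m$. Moreover,
\begin{equation}\label{eq:sum}
\sum_{\ell=\ell_0}^t\frac{F_t(\bz_\ell)}{s_\ell}\lesssim_\theta(1+m)^2\qquad\text{for all }t\ge\ell_0.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi_\ell:=\tr(\bF_\ell B_\ell)=\tr({\rm Id}-s_\ell B_\ell)\ge0$. An eigenspace split by $J$ contributes at most its dimension to $\Phi_\ell$. Any other eigenspace in $\overline\W$ has an index set $I\subset J$. By \eqref{eq:Fequiv} and Lemma~\ref{l:fine}(ii), (iii), it contributes at most $s_\ell^{-1}\sum_{i\in I}F_\ell(u_i)\lesssim s_\ell^{-1}\sum_{i\in I}\delta_{\ell,i}$. Hence
\begin{equation}\label{eq:Phi}
\Phi_\ell\lesssim1+m .
\end{equation}

Suppose that $s_{\ell+1}=s_\ell=:s$. Inversion reverses the order of positive definite operators, so $B_{\ell+1}\ge B_\ell$. For $x\in\overline\W$ and $y:=B_\ell x$,
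\[
(B_{\ell+1}x,x)\ge2(x,y)-((\bF_{\ell+1}+s)y,y)=(B_\ell x,x)+((\bF_\ell-\bF_{\ell+1})y,y).
\]
We take $x=x_{\ell,j}$ and sum over $j\in J$. By \eqref{eq:bessel} and Lemma~\ref{l:proxy}(ii),
\[
\Phi_\ell-\Phi_{\ell+1}=s\,\tr(B_{\ell+1}-B_\ell)\ge\frac{F_\ell(\bz_\ell)-F_{\ell+1}(\bz_\ell)}{4s}\gtrsim_\theta1 .
\]
Together with \eqref{eq:Phi}, this proves the first assertion.

Next put $B_\ell':=(\bF_\ell+s_\ell/2)^{-1}$. Then $B_\ell'-B_\ell=\frac12s_\ell B_\ell B_\ell'\ge\frac12s_\ell B_\ell^2$. If $\ell<k$ and $s_k\ne s_\ell$, then $s_k\le s_\ell/2$, and so $B_\ell'\le B_k$. Also $B_\ell'\le B_t'\le2B_t$ for $\ell\le t$. Thus over any set of levels in $\{\ell_0,\dots,t\}$ on which the $s_\ell$ are distinct, telescoping gives $\sum s_\ell B_\ell^2\le4B_t$. The set $\{\ell_0,\dots,t\}$ is a union of at most $p$ such sets. By \eqref{eq:ztrace},
\[
\sum_{\ell=\ell_0}^t\frac{F_t(\bz_\ell)}{s_\ell}\le4\,\tr\Big(\bF_t\sum_{\ell=\ell_0}^ts_\ell B_\ell^2\Big)\le16\,p\,\Phi_t .
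\]
Now \eqref{eq:sum} follows from \eqref{eq:Phi}.
\end{proof}

\subsection{AFEM optimality}\label{subsec:optimality}

The quality of a competing mesh $\T\in\TT$ may be measured by its best approximation error or by its eigenvalue error. We allow the smaller of the two:
\[
{\rm err}(\T)^2:=\min\Big\{\sum_{j\in\bar J}|||u_j-G_\T u_j|||^2,\ \sum_{j\in\bar J}(\lambda_{\T,j}-\lambda_j)\Big\}.
\]

\begin{theorem}[Instance optimality for eigenvalue clusters]\label{t:main}
Let $J$ be any finite nonempty index set, let $\T_0\in\TT$ be any mesh with $\dim\V_0\ge\max J$, and let $0<\theta<1$. Let $\ell_0<\infty$ be the level defined in \S\ref{subsec:theoretical}. For every $A\ge1$ there is $C\ge1$, depending only on $\T_\circ$, $r$, $\theta$, $C_{\rm mark}$ and $A$, such that for all $L\ge0$ and $\T\in\TT$,
\begin{equation}\label{eq:main}
{\rm err}(\T)^2\le A\,e_L^2\qquad\Longrightarrow\qquad\#\T_L\le C(1+m)^2\,(\#\T+\#\T_{\ell_0}).
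\end{equation}
\end{theorem}

\begin{proof}
We may assume $L>\ell_0$. Take $\kappa$ from Proposition~\ref{p:two} with $\vartheta=(1+\theta)/2$. By \eqref{eq:Fequiv} and Lemma~\ref{l:proxy}(i), there is $\kappa'>0$, depending only on $\theta$, $\T_\circ$ and $r$, such that for $\ell\ge\ell_0$ and $\T^a\in\TT$,
\begin{equation}\label{eq:kappa}
F_{\T^a}(\bz_\ell)\le\kappa's_\ell\qquad\Longrightarrow\qquad E_{\T^a}(\bz_\ell)^2\le\tfrac\kappa2\,\eta_\ell(\bz_\ell)^2 .
\end{equation}

{\it Step 1: the competitor.} Let $\T^{(0)}:=\T\vee\T_{\ell_0}$. Both sums in ${\rm err}(\cdot)^2$ decrease under refinement, and Lemma~\ref{l:fine} applies on $\T^{(0)}$. Hence $\tr\bF_{\T^{(0)}}\lesssim As_L$. Define $\T^{(i+1)}:=\refine(\T^{(i)},\T^{(i)})$. Since $C_1\gamma\le\frac14$, Lemma~\ref{l:F} and \eqref{eq:releff} give
\begin{equation}\label{eq:uniform}
F_{\T^{(i+1)}}(v)\le q\,F_{\T^{(i)}}(v),\qquad v\in\D,
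\end{equation}
with $q<1$ depending only on $\theta$, $\T_\circ$ and $r$. So for some $k$ depending only on these and on $A$, the mesh $\T^*:=\T^{(k)}$ satisfies $4\,\tr\bF_{\T^*}\le\kappa's_L$. By \eqref{eq:ztrace} and \eqref{eq:closure},
\begin{equation}\label{eq:star}
F_{\T^*}(\bz_\ell)\le\kappa's_\ell\quad(\ell_0\le\ell<L),\qquad\#\T^*\le C(k)(\#\T+\#\T_{\ell_0}).
\end{equation}

{\it Step 2: charging the marked elements.} For $\ell_0\le\ell<L$, let $\tau(\ell)$ be the first level $\tau\ge\ell$ with $F_\tau(\bz_\ell)\le\kappa's_\ell$. It exists by Lemma~\ref{l:h}, \eqref{eq:Fequiv} and \eqref{eq:rho}, and it may exceed $L$. By \eqref{eq:kappa} and \eqref{eq:star}, Proposition~\ref{p:two} applies to $\bz_\ell$ and the meshes $\T_\ell$, $\T_{\tau(\ell)}$, $\T^*$. The resulting set $\R$ has the D\"orfler property by Lemma~\ref{l:proxy}(iii). Near-minimality of $\M_\ell$ gives
\begin{equation}\label{eq:charge}
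\#\M_\ell\lesssim_\theta\#\big((\Bis(\T^*)\cap\Bis(\T_{\tau(\ell)}))\setminus\Bis(\T_\ell)\big).
\end{equation}

{\it Step 3: counting the charges.} Suppose that $S\in\Bis(\T^*)$ occurs on the right of \eqref{eq:charge} for some $\ell$. Let $t$ be the last level with $S\notin\Bis(\T_t)$. Every $\ell$ for which $S$ occurs satisfies $\ell\le t<\tau(\ell)$, and hence $F_t(\bz_\ell)>\kappa's_\ell$. By \eqref{eq:sum}, the number of such $\ell$ is $\lesssim_\theta(1+m)^2$. Therefore
\[
\sum_{\ell=\ell_0}^{L-1}\#\M_\ell\lesssim_\theta(1+m)^2\,\#\T^* .
\]
The theorem follows from \eqref{eq:closure} and \eqref{eq:star}.
\end{proof}

\begin{remark}[Eigenfunction errors]\label{r:functions}
{\rm
For $\ell\ge\ell_0$, Lemma~\ref{l:fine}(i) shows that the sum $\sum_{j\in J}\min_{y\in\W_j}|||u_{\ell,j}-y|||^2$ lies between $\frac12e_\ell^2$ and $\frac32e_\ell^2$. Now let $m=0$. The operator $\Lambda_\ell$ of \cite{Gal15,BD16} is $G_\ell$ followed by the $L_2$ projection onto ${\rm span}\{u_{\ell,j}\}_{j\in J}$. By \eqref{eq:devp} it is the energy projection onto that space. So Lemma~\ref{l:fine}(iii) gives
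\[
\tfrac12e_\ell^2\le\sum_{j\in J}|||u_j-\Lambda_\ell u_j|||^2\le\tfrac32e_\ell^2 .
\]
Since $A$ is arbitrary, Theorem~\ref{t:main} also holds with either of these errors, or with $\eta_L^2$, in place of $e_L^2$.
}
\end{remark}

\begin{remark}[Robustness with respect to the cluster]
{\rm
A fixed initial mesh admits only finitely many sets $J$. This is why we distinguish $\T_0$ from $\T_\circ$: the constant $C$ in \eqref{eq:main} serves for all $\T_0\in\TT$ and all $J$. Apart from $m$, the cluster enters only through the additive term $\#\T_{\ell_0}$. If $\T_0$ is sufficiently fine, as assumed in \cite{BD16}, then $\ell_0=0$.
}
\end{remark}

\begin{remark}[Limits of the result]
{\rm
We give no explicit bound for $\ell_0$. Its finiteness uses the connectedness of $\Omega$; otherwise the algorithm may refine the wrong component forever.

If $m>0$, the competitor in \eqref{eq:main} must approximate the full eigenspaces. Suppose that $J$ contains the largest index of every eigenvalue it meets. Then $\sum_{j\in\bar J}\delta_{\T,j}\le(1+m)\sum_{j\in J}\delta_{\T,j}$. Taking $A=1+m$ gives instance optimality with the error summed over $J$ on both sides. For other split clusters we have neither proved nor disproved this stronger form.

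We have assumed exact solves, and we have not treated variable coefficients.
}
\end{remark}

To state the consequences for rates, let
\[
|\mathbf u|_\sigma:=\sup_{n\ge\#\T_\circ}n^\sigma\min_{\T\in\TT,\ \#\T\le n}\Big(\sum_{j\in\bar J}|||u_j-G_\T u_j|||^2\Big)^{1/2},\qquad\sigma>0,
\]
where $n$ is real. This quantity is finite exactly when $(u_j)_{j\in\bar J}$ lies in the approximation class of order $\sigma$ used in \cite{BD16}.

\begin{corollary}[Optimal rates for eigenvalues and eigenspaces]\label{c:rates}
In the setting of Theorem~\ref{t:main} with $A=1$, put $C_*:=2C(1+m)^2$. Suppose that $\#\T_\ell>C_*\#\T_{\ell_0}$, which holds for all but finitely many $\ell$. Then $e_\ell<{\rm err}(\T)$ for every $\T\in\TT$ with $\#\T\le\#\T_\ell/C_*$. In particular, for every $\sigma>0$,
\begin{equation}\label{eq:rates}
\sum_{j\in J}(\lambda_{\ell,j}-\lambda_j)\le C_*^{2\sigma}\,(\#\T_\ell)^{-2\sigma}\,|\mathbf u|_\sigma^2 .
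\end{equation}
The eigenfunction errors of Remark~\ref{r:functions} obey the same bound with an extra factor $\frac32$.
\end{corollary}

\begin{proof}
If ${\rm err}(\T)\le e_\ell$, then \eqref{eq:main} gives $\#\T_\ell\le\frac12C_*(\#\T+\#\T_{\ell_0})<\#\T_\ell$, a contradiction. For \eqref{eq:rates}, take $n=\#\T_\ell/C_*$ in the definition of $|\mathbf u|_\sigma$.
\end{proof}

For $m=0$ this contains \eqref{eq:intro}. If $\T_0=\T_\circ$ and $\ell_0=0$, then \eqref{eq:rates} holds on the remaining levels as well, with an extra factor $2$. Indeed, there $\#\T_\ell\le C_*\#\T_\circ$, and $e_\ell^2\le e_0^2\le2(\#\T_\circ)^{-2\sigma}|\mathbf u|_\sigma^2$ by Lemma~\ref{l:fine}(iii). This recovers the optimality theorem of \cite{BD16}, now for all $\theta<1$.

We close with Poisson's problem, for which \S\ref{subsec:coarse} and \S\ref{subsec:theoretical} are not needed.

\begin{theorem}[Instance optimality for Poisson's problem]\label{t:source}
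Let $f\in L_2(\Omega)$, $u:=\K f$, $0<\theta<1$ and $A\ge1$. Run the loop of \S\ref{sec:intro} from any $\T_0\in\TT$ with the indicators $\eta_\ell(u;\{T\})$. Then for all $L\ge0$ and $\T\in\TT$,
\[
E_\T(u)\le A\,E_L(u)\qquad\Longrightarrow\qquad\#\T_L\le C(\#\T+\#\T_0),
\]
where $C$ depends only on $\T_\circ$, $r$, $\theta$, $C_{\rm mark}$ and $A$.
\end{theorem}

\begin{proof}
Fix $\gamma:=\min\{\frac12,\theta/(4C_1)\}$, and take $\kappa$ from Proposition~\ref{p:two} with $\vartheta=\theta$. Lemma~\ref{l:F}, \eqref{eq:releff} and \eqref{eq:dorfler} give $F_{\ell+1}(u)\le qF_\ell(u)$ with $q<1$. So there is $p\lesssim_\theta1$ with $E_{\ell+p}(u)^2\le\frac\kappa2\eta_\ell(u)^2$ for all $\ell$.

As in \eqref{eq:uniform}, a bounded number of global refinements of $\T$ gives a mesh $\T^*$ with $\#\T^*\le C\#\T$ and $E_{\T^*}(u)^2\le\frac\kappa2\eta_\ell(u)^2$ for all $\ell\le L$. Proposition~\ref{p:two} and near-minimality of $\M_\ell$ yield
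\[
\#\M_\ell\lesssim_\theta\#\big((\Bis(\T^*)\cap\Bis(\T_{\ell+p}))\setminus\Bis(\T_\ell)\big),\qquad\ell<L.
\]
Each simplex occurs on the right for at most $p$ values of $\ell$. Hence $\sum_{\ell<L}\#\M_\ell\lesssim_\theta\#\T^*$, and \eqref{eq:closure} completes the proof.
\end{proof}

\end{document}
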